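\documentclass[oneside,10pt]{amsart}
\usepackage[a4paper,width=160mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pt}{\partial}
\newcommand{\ld}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
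\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\rea}{Re}

\begin{document}

\title[Scattering on waveguides in the full critical range]{Large data scattering for the defocusing NLS on waveguide manifolds: the Hani--Pausader conjecture in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\geq3$ and let $Y$ be a closed Riemannian manifold of dimension $m\in\{1,2\}$. We prove that every $H^1$-solution of the defocusing nonlinear Schr\"odinger equation on $\R^d\times Y$, with single or combined powers in the closed range $[\frac4d,\frac4{d+m-2}]$, is global and scatters. This includes the mass-critical endpoint, the energy-critical endpoint and the doubly critical equation on $\R^d\times\T^2$. Together with the known results for $d\leq2$, it proves the scattering conjecture of Hani and Pausader. The main ingredients are an endpoint estimate in $L^\infty_y$, a counting argument for weak limits which replaces the stability theory on the waveguide, and a short proof of scattering for the resonant system based on finite differences.
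\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}
We study the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\pt_t+\Delta_x+\Delta_y)u=F(u):=\mu|u|^pu+|u|^qu,\qquad \mu\geq0,
\end{equation}
on $X=\R^d_x\times Y_y$, where $Y$ is a smooth closed Riemannian manifold of dimension $m\geq1$. The model case is the waveguide $\R^d\times\T^m$.

A widely spread wave on $X$ disperses in $d$ directions only, whereas a concentrated wave sees all $d+m$ directions. On this basis Hani and Pausader \cite{HP} predicted that the defocusing NLS on $\R^d\times\T^m$ scatters for all data of finite energy whenever the power is at least mass-critical on $\R^d$ and at most energy-critical on $\R^{d+m}$. For \eqref{nls} this is the condition
\begin{equation}\label{range}
\frac4d\leq p\leq q\leq\frac4{d+m-2},
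\end{equation}
which forces $m\leq2$. We refer to the case $\mu=0$, $Y=\T^m$ of this prediction as the \emph{Hani--Pausader conjecture}.

The interior of the range, which is non-empty only for $m=1$, was settled by Tzvetkov and Visciglia \cite{TV16}. The endpoints have been reached when the nonlinearity is cubic or quintic:
\begin{itemize}
\item the mass-critical problem on $\R\times\T$ \cite{CGZ} and on $\R^2\times\T$ \cite{CGYZ,YZ18};
\item the energy-critical problem on $\R^2\times\T$ and on $\R^3\times\T$ \cite{Zhao21};
\item the doubly critical problem on $\R\times\T^2$ \cite{HP,CGZ} and on $\R^2\times\T^2$ \cite{Zhao19,YZ23}.
\end{itemize}
These proofs exploit the algebraic form of the nonlinearity, which is absent in all remaining cases. For non-algebraic powers, Luo \cite{LuoCrit} studied small data scattering in critical spaces on waveguides, and Kwak \cite{Kwak} proved global well-posedness of the energy-critical equation on tori. In the focusing setting, scattering below the ground state on $\R^d\times\T$ in high dimensions was obtained by Luo \cite{Luo24} for a single power and by Forcella, Luo and Zhao \cite{FLZ} for combined powers, in both cases in the open range $(\frac4d,\frac4{d-1})$. To our knowledge, no large data scattering result on a waveguide was available at a non-algebraic endpoint.

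\subsection{Main results}
Our first result covers the whole range \eqref{range} for $d\geq3$ and every cross-section. The precise notion of solution is given in Subsection \ref{sub local}.

\begin{theorem}[Large data scattering]\label{thm main}
Let $d\geq3$, $m\in\{1,2\}$, $\mu\geq0$ and assume \eqref{range}. For every $u_0\in H^1(X)$, equation \eqref{nls} has a unique global solution $u\in C(\R;H^1(X))$ with $u(0)=u_0$. It satisfies
\[
\|u\|_{L^{\frac{2(d+2)}d}(\R\times X)}+\|u\|_{L^{\frac{2(d+m+2)}{d+m-2}}(\R\times X)}\leq C(\|u_0\|_{H^1}),
\]
and there exist $\phi^\pm\in H^1(X)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it(\Delta_x+\Delta_y)}\phi^\pm\|_{H^1(X)}=0.
\]
\end{theorem}

The works listed above contain all cases with $d\leq2$. Hence Theorem \ref{thm main} completes the proof of the Hani--Pausader conjecture.

At the mass-critical endpoint, widely spread solutions are governed by an averaged equation. Let $\Gamma$ be the closure of $\{e^{i\theta\Delta_y}:\theta\in\R\}$ in the strong operator topology of $L^2(Y)$. It is a compact abelian group, and we write $d\gamma$ for its Haar probability measure. For $\mu_0\geq0$ the \emph{resonant system} is
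\begin{equation}\label{res}
(i\pt_t+\Delta_x)v=\cF(v),\qquad \cF(g):=\mu_0\int_\Gamma\gamma^{-1}\big(|\gamma g|^{\frac4d}\gamma g\big)\,d\gamma.
\end{equation}
On the standard torus, the integral is the mean over $\theta\in[0,2\pi]$.

\begin{theorem}[Scattering for the resonant system]\label{thm res}
Let $d\geq3$ and $m\in\{1,2\}$. For every $v_0\in\cH:=L^2(\R^d;H^1(Y))$ the solution of \eqref{res} with $v(0)=v_0$ is global, scatters in $\cH$, and satisfies
\[
\|v\|_{L^{\frac{2(d+2)}d}(\R\times\R^d;H^1(Y))}\leq C(\|v_0\|_{\cH}).
\]
\end{theorem}

For $y$-independent data this is Dodson's theorem \cite{Dodson}. We follow his strategy, which combines a long time Strichartz estimate with a frequency localized interaction Morawetz inequality. However, we prove the long time estimate for the finite differences $e^{-ih\cdot\xi(t)}v(t,x+h)-v(t,x)$, where $\xi(t)$ is the frequency center. No induction on frequencies is then needed, and the estimate uses only a Lipschitz bound for $\cF$ in $L^2(Y)$.

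To pass to Theorem \ref{thm main}, we use the interaction Morawetz inequality to separate large from small scales, as Tao, Visan and Zhang \cite{TVZ07} did for combined powers on $\R^d$. The two limiting regimes are those identified in \cite{HP,IP}. Two difficulties remain.

First, $H^1(Y)$ does not embed into $L^\infty(Y)$ when $m=2$. We show that free $H^1$-waves nevertheless belong to $L^{2(d+2)/d}_{t,x}L^\infty_y$, globally in time. The nonlinear estimates then reduce to the ordinary chain rule.

Second, in high dimensions $F'$ is only H\"older continuous, and the Euclidean stability theory \cite{TaoVisan} relies on the full dispersion of $\R^{d+m}$. We use no stability theory on $X$. Instead, we show that a solution with a large space-time norm contains many bubbles, and that each family of mutually close bubbles is also visible in the free evolution of the initial datum. This bounds the number of families, and the limiting equations bound the size of each family. The use of the free evolution to count intervals goes back to \cite{Tao05}, and weak limits play a related role in \cite{Kwak}.

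\begin{remark}
The bounds in both theorems are obtained by compactness and are not explicit. The defocusing sign is used in the Morawetz inequality and in the energy bounds. The endpoint versions of the focusing results in \cite{Luo24,FLZ} are not treated here.
\end{remark}

Section \ref{sec lin} contains the linear estimates and the Morawetz inequality. Theorem \ref{thm res} is proved in Section \ref{sec res} and Theorem \ref{thm main} in Section \ref{sec main}.

\subsection{Notations and preliminaries}
All constants may depend on $d,Y,p,q,\mu,\mu_0$. We pass to subsequences without relabeling. Set $D=d+m$, $\Delta=\Delta_x+\Delta_y$, $\cD u=(u,\nabla_{x,y}u)$ and
\[
r=\frac{2(d+2)}d,\qquad r_*=\frac{2(d+2)}{D-2},\qquad b=\frac{2(D+2)}{D-2},\qquad \bar r=\frac{2d}{d-2}.
\]
Thus $2<r<4$ and $r<b$, and $r_*=r$ if $m=2$. For functions on $Y$ we write $\la f,g\ra=\int_Yf\bar g$ and $|f|_s=\|f\|_{H^s(Y)}$. The norm of $L^2(X)$ is $\|\cdot\|_2$. We abbreviate $L^a(I\times\R^d;H^s(Y))$ to $L^aH^s(I)$, and define $L^aL^2(I)$ and $L^aL^\infty(I)$ likewise. Finally,
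\[
S(u;I)=\|u\|^r_{L^rL^2(I)},\qquad Z=L^rL^\infty\cap L^{r_*}L^\infty,\qquad \omega(u;I)=\|u\|^r_{L^rL^\infty(I)}+\|u\|^{r_*}_{L^{r_*}L^\infty(I)}.
\]
If $V$ solves a Schr\"odinger equation on an interval $I$, its \emph{incoming wave} on $I$ is the solution $\ell$ of the corresponding free equation with $V(s)-\ell(s)\to0$ in the data space as $s\downarrow\inf I\in[-\infty,\infty)$.

We use the following known results.

\subsubsection*{Estimates on $\R^d$}
If $(i\pt_t+\Delta_x)v=G_1+G_2$, then by \cite{KT}
\begin{equation}\label{str}
\|v\|_{L^\infty_tL^2_x\cap L^r_{t,x}\cap L^2_tL^{\bar r}_x}\lesssim\|v(t_0)\|_{L^2_x}+\|G_1\|_{L^{r'}_{t,x}}+\|G_2\|_{L^2_tL^{\bar r'}_x}.
\end{equation}
Moreover, for $r\leq a<\infty$,
\begin{equation}\label{disp}
\|e^{it\Delta_x}f\|_{L^a_{t,x}}\lesssim\||\nabla_x|^{\frac d2-\frac{d+2}a}f\|_{L^2_x},\qquad\|e^{it\Delta_x}f\|_{L^r_x}\lesssim|t|^{-\frac2r}\|f\|_{L^{r'}_x}.
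\end{equation}
If $v$ has frequencies $|\xi|\sim M$ and $G_2=0$, local smoothing \cite{CS} and the Christ--Kiselev lemma \cite{CK} give
\begin{equation}\label{ls}
\sup_{x_0}\|v\|_{L^2(I\times B(x_0,R))}\lesssim(R/M)^{\frac12}\big(\|v(t_0)\|_{L^2_x}+\|G_1\|_{L^{r'}_{t,x}}\big).
\end{equation}
If $\hat f,\hat g$ are supported in subsets of $B(0,CK)$ at distance at least $\ve K$, and $s>\frac{d+3}{d+1}$, then by \cite{Tao03}
\begin{equation}\label{bil}
\big\||e^{it\Delta_x}f|\,|e^{it\Delta_x}g|\big\|_{L^s_{t,x}}\lesssim_\ve K^{d-\frac{d+2}s}\|f\|_{L^2_x}\|g\|_{L^2_x}.
\end{equation}
By Khinchin's inequality these estimates extend to functions with values in a Hilbert space, in particular in $H^s(Y)$. As observed in \cite{TV12}, they then also hold with $\Delta$ in place of $\Delta_x$, because $e^{it\Delta_y}$ is unitary on $H^s(Y)$.

\subsubsection*{Estimates on $Y$}
Let $P^x_K$ and $P^y_N$, with $K,N\in\{1,2,4,\dots\}$, be smooth inhomogeneous Littlewood--Paley projections. The kernel of $P^y_{\leq N}$ is $O(N^m(1+N\operatorname{dist}(y,y'))^{-A})$ for every $A$, so Bernstein's inequalities hold. For $m=2$, the semiclassical Strichartz estimate of Burq, G\'erard and Tzvetkov \cite{BGT}, followed by Bernstein's inequality, gives
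\begin{equation}\label{bgt}
\|e^{it\Delta_y}P^y_Ng\|_{L^r(I;L^\infty(Y))}\lesssim N^{1-\frac2r}|P_N^yg|_0\qquad\text{if }|I|\leq N^{-1}.
\end{equation}

\subsubsection*{The energy-critical equation on $\R^D$}
\begin{theorem}[\cite{RV,Visan,TaoVisan}]\label{thm euc}
Let $D\geq4$ and $\mu_1\geq0$. Let $V\in C(I;\dot H^1(\R^D))\cap L^b(I\times\R^D)$ solve $(i\pt_t+\Delta)V=\mu_1|V|^{\frac4{D-2}}V$ with $\|V\|_{L^\infty\dot H^1}\leq E$, and let $\ell$ be its incoming wave. Then $\|V\|_{L^b(I\times\R^D)}\leq C(E)$. Moreover, if one of $\|V\|_{L^b(I\times\R^D)}$ and $\|\ell\|_{L^b(I\times\R^D)}$ is at least $\eta>0$, then the other is at least $c(E,\eta)>0$.
\end{theorem}
In the last assertion, one implication is the Strichartz estimate. The other is the stability theorem applied to the zero solution, see also \cite[Thm.~3.8]{KV}.

\section{Linear estimates and the interaction Morawetz inequality}\label{sec lin}
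\subsection{An endpoint estimate in $L^\infty_y$}

\begin{proposition}[Endpoint estimate]\label{prop Z}
Let $u=e^{it\Delta}f$ with $\|f\|_{H^1}\leq1$.
\begin{itemize}
\item[(i)] We have $\|u\|_{Z(\R)}+\|u\|_{L^b(\R\times X)}\lesssim1$.
\item[(ii)] For every $\ve>0$ there is $\delta>0$, independent of $f$ and of the interval $J$, such that $\|u\|_{L^rL^2(J)}+\|u\|_{L^b(J\times X)}\leq\delta$ implies $\|u\|_{Z(J)}\leq\ve$.
\end{itemize}
\end{proposition}

\begin{proof}
The $L^b$-bound follows from \eqref{disp} and the Sobolev embedding on $Y$, since $(\frac d2-\frac{d+2}b)+(\frac m2-\frac mb)=1$. If $m=1$, then
\[
\|g\|_{L^\infty(Y)}\lesssim|g|_0^{1/2}|g|_1^{1/2},\qquad\|g\|_{L^\infty(Y)}\lesssim\|g\|_{L^b(Y)}^\theta|g|_1^{1-\theta},\qquad\theta=\tfrac b{b+2}.
\]
As $\|u\|_{L^rH^1}\lesssim1$ and $\frac1{r_*}=\frac\theta b+\frac{1-\theta}r$, both claims follow from H\"older's inequality. From now on let $m=2$.

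\subsubsection*{Step 1: A gain for small cubes}
Suppose that $f$ lies in the range of $P^y_N$ and has $x$-frequencies in a cube of side $O(\Lambda)$, where $1\leq\Lambda\leq N$. We claim that
\begin{equation}\label{cube}
\|u\|_{L^rL^\infty}\lesssim(\Lambda/N)^{\frac1r}N\|f\|_2.
\end{equation}
By Galilean invariance we may center the cube at the origin. Write $u=e^{it\Delta_y}g$ with $g=e^{it\Delta_x}f$, and let $I=[t_0,t_0+(\Lambda N)^{-1}]$. Inserting $g(t)=g(t_0)+\int_{t_0}^t\pt_tg$ into \eqref{bgt}, we find for each fixed $x$
\[
\|u\|_{L^r(I;L^\infty_y)}\lesssim N^{1-\frac2r}\Big(|g(t_0)|_0+\int_I|\pt_tg|_0\Big)\lesssim N^{1-\frac2r}|I|^{-\frac1r}\big\||g|_0+|I|\,|\Delta_xg|_0\big\|_{L^r(I)}.
\]
Take $r$-th powers, sum over a partition of $\R$ and integrate in $x$. Since $|I|\Lambda^2\leq1$, \eqref{str} gives \eqref{cube}.

\subsubsection*{Step 2: Almost orthogonality}
For $\nu=(k,j)$ with $K=2^k\geq1$ and $N=2^{k+j}\geq1$ put
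\[
u_\nu=P^x_KP^y_Nu,\qquad h_\nu(t,x)=\|u_\nu(t,x,\cdot)\|_{L^\infty(Y)},\qquad c_\nu=\|u_\nu(0)\|_{H^1}.
\]
Bernstein's inequality gives $h_\nu\lesssim N|u_\nu|_0$. Together with \eqref{cube} this yields $\|h_\nu\|_{L^r}\lesssim2^{-|j|/r}c_\nu$.

Fix $s\in(\frac{d+3}{d+1},\frac r2)$ close to $\frac r2$, define $s_+$ by $\frac1s+\frac1{s_+}=\frac4r$, and put $\kappa=\frac{d+2}s-d>0$. For $K'\leq K/8$, \eqref{bil} gives $\|h_\nu h_{\nu'}\|_{L^s}\lesssim K^{-\kappa}c_\nu c_{\nu'}$. Estimating $h_\nu$ in $L^r$ and $h_{\nu'}$ by \eqref{disp} gives $\|h_\nu h_{\nu'}\|_{L^{s_+}}\lesssim(K')^{\kappa}c_\nu c_{\nu'}$. Hence the $L^{r/2}$-norm gains the factor $(K'/K)^{\kappa/2}$. Taking a geometric mean with the previous bound, we obtain for some $\kappa'>0$ and all $\nu,\nu'$
\begin{equation}\label{ao}
\|h_\nu h_{\nu'}\|_{L^{r/2}}\lesssim2^{-\kappa'(|j|+|j'|+|k-k'|)}c_\nu c_{\nu'}.
\end{equation}
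By Schur's test, $\|u\|^2_{L^rL^\infty}\leq\sum_{\nu,\nu'}\|h_\nu h_{\nu'}\|_{L^{r/2}}\lesssim\sum c_\nu^2\lesssim1$. This proves (i).

\subsubsection*{Step 3: Proof of (ii)}
The terms with $|j|+|j'|+|k-k'|>n$ contribute $O(2^{-\kappa'n/2})$ to the last double sum. Fix $n$ large. The sum of the remaining products is pointwise at most $C_n\sum_{|j|\leq n}h_\nu^2$. Since $r\leq4$, \eqref{ao} gives
\[
\int_{J\times\R^d}\Big(\sum_{|j|\leq n}h_\nu^2\Big)^{\frac r2}\leq\sum_{|j|,|j'|\leq n}\int_{J\times\R^d}(h_\nu h_{\nu'})^{\frac r2}\lesssim\sup_{|j|\leq n}\|h_\nu\|_{L^r(J\times\R^d)}^{r-2}.
\]
It thus suffices to make $\|h_\nu\|_{L^r(J\times\R^d)}$ small, uniformly in $k$ and in $|j|\leq n$.

Let $K_0\gg2^n$. If $K\leq K_0$, Bernstein's inequality bounds this norm by $C2^nK_0\delta$. If $K>K_0$, split $u_\nu=\sum_Qu_Q$ by a smooth partition of the $x$-frequencies into cubes of side $K/K_0$, and put $h_Q=\|u_Q\|_{L^\infty(Y)}$. By \eqref{cube}, pairs of nearby cubes contribute $O((2^n/K_0)^{2/r})$ to $\|h_\nu^2\|_{L^{r/2}}$. For each of the $O(K_0^{2d})$ other pairs, \eqref{bil} and Bernstein's inequality give
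\[
\|h_Qh_{Q'}\|_{L^s}\lesssim_{n,K_0}K^{d-\frac{d+2}s},\qquad\|h_Qh_{Q'}\|_{L^{b/2}(J\times\R^d)}\lesssim_nK^{\frac4b}\delta^2=K^{d-\frac{d+2}{b/2}}\delta^2.
\]
By H\"older's inequality, the $L^{r/2}(J\times\R^d)$-norm is at most $C_{n,K_0}\delta^c$ with $c>0$. We conclude by choosing first $K_0$ and then $\delta$.
\end{proof}

\subsection{Concentration of free waves}

\begin{lemma}[Concentration of energy]\label{lem energy bubble}
Let $u=e^{it\Delta}f$ with $\|f\|_{H^1}\leq E$ and $\|u\|_{L^b(J\times X)}\geq\eta$. Then there are $c=c(E,\eta)>0$, $\ld\in(0,1]$, $z_0\in X$ and an interval $[t_0,t_0+c\ld^2]\subset J$ on which $\int_{B(z_0,\ld/c)}|u(t)|^2\geq c\ld^2$.
\end{lemma}

\begin{proof}
Let $u_N=(P^x_{\leq N}P^y_{\leq N}-P^x_{\leq N/2}P^y_{\leq N/2})u$, with the second term omitted for $N=1$, and let $c_N=\|u_N(0)\|_{H^1}$. Put $e(a)=\frac{D-2}2-\frac{D+2}a$, so that $e(b)=0$. By \eqref{str} and Bernstein's inequality, $\|u_N\|_{L^a}\lesssim N^{e(a)}c_N$ for $r\leq a\leq\infty$. By H\"older's inequality, for $a$ near $b$,
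\[
\|u_N\|_{L^a(J\times X)}\lesssim N^{e(a)}d_N,\qquad d_N:=(c_N\|u_N\|_{L^b(J\times X)})^{1/2}\lesssim c_N.
\]
Real interpolation between two such exponents $a_-<b<a_+$ gives $\eta^b\lesssim\sum d_N^b\lesssim E^2\sup d_N^{b-2}$. Hence $\|u_N\|_{L^b(J\times X)}\geq c$ for some $N$.

Bernstein's inequality now forces $|J|\geq cN^{-2}$, and the $L^r$-bound forces $|u_N|\geq cN^{\frac{D-2}2}$ at some point $(t_1,z_0)\in J\times X$. Since $|\pt_tu_N|\lesssim EN^{\frac{D+2}2}$, this lower bound persists on a subinterval of $J$ of length $cN^{-2}$. The claim follows with $\ld=N^{-1}$ from the kernel bounds, the tail of the kernel being controlled by $\|u(t)\|_{L^{2D/(D-2)}}\lesssim E$.
\end{proof}

A \emph{frame} is a sequence $\cO=(\ld_n,t_n,x_n,\xi_n)_n$ in $(0,\infty)\times\R\times\R^d\times\R^d$. It acts on functions and on intervals by
\[
(\cO_nv)(s,x)=\ld_n^{\frac d2}e^{-i(\ld_nx\cdot\xi_n+\ld_n^2s|\xi_n|^2)}v(t_n+\ld_n^2s,\,x_n+2\ld_n^2s\xi_n+\ld_nx),\qquad\cO_nI=\ld_n^{-2}(I-t_n).
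\]
Together with the phase rotations, these maps form a Lie group. It preserves $S$, the norm of $\cH$, the equation $(i\pt_t+\Delta_x)v=0$ and the system \eqref{res}. Along a subsequence, two frames are either \emph{equivalent}, meaning that $\cO_n'\cO_n^{-1}$ converges in this group, or \emph{orthogonal}, meaning that it leaves every compact set. The \emph{limit in the frame} $\cO$ of functions $v_n$ or intervals $I_n$ is the weak limit of $\cO_nv_n$ or the limit of $\cO_nI_n$.

\begin{lemma}[Concentration of mass]\label{lem mass bubble}
Let $\ell_n=e^{it\Delta_x}f_n$ with $\|f_n\|_\cH\leq E$.
\begin{itemize}
\item[(i)] If $S(\ell_n;J_n)\geq\eta$, there is a frame in which the limits $\ell$ of $\ell_n$ and $J$ of $J_n$ satisfy $S(\ell;J)\geq c(E,\eta)>0$.
\item[(ii)] If $\ell^1,\dots,\ell^k$ are the limits of $\ell_n$ in pairwise orthogonal frames, then $\sum_jS(\ell^j;\R)\lesssim E^r$.
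\end{itemize}
\end{lemma}

\begin{proof}
(i) Expand $f_n$ in eigenfunctions of $\Delta_y$. By \eqref{str} and the $\cH$-bound, the modes beyond the first $C(E,\eta)$ contribute at most $\frac12\eta^{1/r}$ to the $L^rL^2$-norm. Hence the coefficient $g_n\in L^2(\R^d)$ of one fixed eigenfunction satisfies $\|e^{it\Delta_x}g_n\|_{L^r(J_n\times\R^d)}\geq c$.

We apply the linear profile decomposition \cite{BV}, \cite[Sec.~4]{KV}. It provides pairwise orthogonal frames $\cO^j$ in which $e^{it\Delta_x}g_n$ has limits $e^{it\Delta_x}\phi^j$, such that $\sum\|\phi^j\|_{L^2}^2\leq E^2$ and
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\Big\|e^{it\Delta_x}g_n-\sum_{j\leq k}(\cO^j_n)^{-1}e^{it\Delta_x}\phi^j\Big\|_{L^r_{t,x}}=0.
\]
Products of distinct terms of the sum tend to zero in $L^{r/2}$. With $J^j=\lim\cO_n^jJ_n$ we obtain
\[
c^r\leq\sum_j\|e^{it\Delta_x}\phi^j\|^r_{L^r(J^j\times\R^d)}\lesssim E^2\sup_j\|e^{it\Delta_x}\phi^j\|^{r-2}_{L^r(J^j\times\R^d)},
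\]
and one of the frames $\cO^j$ has the required property.

(ii) Fix $R$ and attach to each frame the region $\{|t-t_n|\leq R\ld_n^2,\ |x-x_n-2(t-t_n)\xi_n|\leq R\ld_n\}$. For two orthogonal frames, the intersection of the regions has vanishing relative measure in the larger one. Indeed, either the ratio of the scales degenerates, or the rescaled relative velocity tends to infinity, or the regions are eventually disjoint. Remove each intersection from the larger region. The resulting sets are disjoint, so weak lower semicontinuity and $R\to\infty$ give $\sum_jS(\ell^j;\R)\leq\liminf S(\ell_n;\R)\lesssim E^r$.
\end{proof}

\subsection{The interaction Morawetz inequality}
For $w:\R^d\to L^2(Y)$ put $\rho=|w|_0^2$, $\pi=\ima\la\nabla_xw,w\ra$ and
\[
\cI(w)=\iint\frac{x-x'}{|x-x'|}\cdot\pi(x)\rho(x')\,dxdx',\qquad\cQ(w)=\sup_{x_0,R}R^{-3}\Big(\int_{B(x_0,R)}\rho\Big)^2.
\]
Since the kernel is odd, $\cI$ is unchanged if $\nabla_x$ is replaced by $\nabla^\xi:=\nabla_x-i\xi$. The next lemma is the vector-valued form of the inequality in \cite{CKSTT,TVZ07}, see also \cite{TV16}.

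\begin{lemma}[Interaction Morawetz inequality]\label{lem mor}
Let $w\in C([t_1,t_2];H^1_xL^2_y)$ solve $(i\pt_t+\Delta_x)w=G+e$, where $G$, $e$ and their $x$-gradients belong to $L^{r'}L^2$. Assume that
\[
\ima\la G,w\ra=0,\qquad\rea\big(\la\nabla_xw,G\ra-\la\nabla_xG,w\ra\big)=-\nabla_x\cP\quad\text{with }0\leq\cP\in L^1_{t,x}.
\]
Then for every $\xi\in\R^d$
\[
c\int_{t_1}^{t_2}\cQ(w)\,dt\leq\cI(w)\Big|_{t_1}^{t_2}+C\int_{t_1}^{t_2}\Big(\|w\|_2^2\|e\|_{L^{\bar r'}_xL^2_y}\|\nabla^\xi w\|_{L^{\bar r}_xL^2_y}+\|w\|_2\|\nabla^\xi w\|_2\|\ima\la e,w\ra\|_{L^1_x}\Big)dt.
\]
\end{lemma}

\begin{proof}
By Galilean invariance we may take $\xi=0$. We have
\begin{align*}
\pt_t\rho&=-2\operatorname{div}\pi+2\ima\la e,w\ra,\\
\pt_t\pi_k&=-2\pt_l\rea\la\pt_kw,\pt_lw\ra+\tfrac12\pt_k\Delta_x\rho-\pt_k\cP+2\rea\la\pt_kw,e\ra-\pt_k\rea\la e,w\ra.
\end{align*}
Let $a=|x-x'|$, regularized as usual by $(\delta^2+|x-x'|^2)^{1/2}$. The terms of $\frac d{dt}\cI$ which do not contain $e$ are
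\[
2\iint a_{kl}\big(\rea\la\pt_kw,\pt_lw\ra(x)\rho(x')-\pi_k(x)\pi_l(x')\big)+\iint\Delta_x a\,\cP(x)\rho(x')-\frac12\iint\Delta_x^2a\,\rho(x)\rho(x').
\]
The first is non-negative by the convexity of $a$, symmetrization and the Cauchy--Schwarz inequality. The second is non-negative. The third dominates $c\cQ(w)$, because $-\Delta_x^2|x|$ is a positive multiple of $\delta_0$ for $d=3$ and of $|x|^{-3}$ for $d\geq4$.

The terms containing $e$ are bounded by a constant times
\[
\|w\|_2^2\int|e|_0|\nabla_xw|_0+\int|e|_0|w|_0\,(|\cdot|^{-1}*\rho)+\|w\|_2\|\nabla_xw\|_2\int|\ima\la e,w\ra|.
\]
For the middle term let $g=|w|_0$. Splitting the convolution at an optimal radius gives $\||\cdot|^{-1}*g^2\|_{L^\infty}\lesssim\|g\|_{L^2}\|g\|_{L^{\bar r}}$. The Gagliardo--Nirenberg inequality gives $\|g\|^2_{L^{\bar r}}\lesssim\|g\|_{L^2}\|\nabla g\|_{L^{\bar r}}$. Since $|\nabla g|\leq|\nabla_xw|_0$, the claim follows.
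\end{proof}

\section{Scattering for the resonant system: Proof of Theorem \ref{thm res}}\label{sec res}
\subsection{Local theory}
Fix $\sigma\in(1-\frac1r,1)$. The mean of a continuous function of $e^{i\theta\Delta_y}$ over $\theta\in[T_0,T_0+T]$ converges to its Haar integral as $T\to\infty$, uniformly in $T_0$. Hence \eqref{bgt} for $m=2$, and the Sobolev embedding for $m=1$, give
\[
\int_\Gamma\|\gamma g\|^r_{L^\infty(Y)}\,d\gamma\lesssim|g|_\sigma^r.
\]
Every $\gamma$ is unitary on $H^s(Y)$, so the chain rule yields
\begin{equation}\label{Fest}
|\cF(g)|_1\lesssim|g|_\sigma^{\frac4d}|g|_1,\qquad|\cF(g)-\cF(g')|_0\lesssim(|g|_\sigma+|g'|_\sigma)^{\frac4d}|g-g'|_0.
\end{equation}
Moreover, $\cF$ is the $L^2(Y)$-gradient of $\cG(g)=\frac{\mu_0}r\int_\Gamma\|\gamma g\|^r_{L^r(Y)}d\gamma$, and $\la\cF(g),g\ra=r\cG(g)$. Thus $G=\cF(w)$ has the structure required in Lemma \ref{lem mor}, with $\cP=(r-2)\cG(w)$. Differentiating $\cG(e^{i\theta\Delta_y}g)=\cG(g)$ gives $\ima\la\nabla_y\cF(g),\nabla_yg\ra=0$, first for smooth $g$ and then for $g\in H^1(Y)$ by \eqref{Fest}.

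A solution of \eqref{res} is a function in $C(I;\cH)$ which belongs to $L^rH^1$ locally in time and satisfies Duhamel's formula.

\begin{lemma}[Local theory]\label{lem local res}
Every datum in $\cH$ generates a unique maximal solution, along which $\|v\|_2$ and $\|v\|_\cH$ are conserved. For solutions with $\cH$-norm at most $E$ the following hold.
\begin{itemize}
\item[(i)] $\|v\|_{L^rH^1(I)}+\|\cF(v)\|_{L^{r'}H^1(I)}\leq C(E,S(v;I))$. In particular, if $S$ is finite up to an endpoint of $I$, then $v$ extends past this endpoint or scatters.
\item[(ii)] There is $\eta_0=\eta_0(E)>0$ with the following property. If $\ell$ is the incoming wave of $v$ on $I$ and one of $S(v;I)$, $S(\ell;I)$ is at most $\eta_0$, then the two are comparable.
\item[(iii)] If $S(v;I)$ and $S(\tilde v;I)$ are at most $A$, then
\[
\|v-\tilde v\|_{L^\infty_tL^2_{x,y}\cap L^rL^2(I)}\leq C(E,A)\|v(t_0)-\tilde v(t_0)\|_2.
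\]
If only $S(v;I)\leq A$ is assumed and $\|v(t_0)-\tilde v(t_0)\|_2$ is small in terms of $E$ and $A$, then $\tilde v$ exists on $I$ and the same bound holds.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{str} and \eqref{Fest}, the Duhamel map on a short interval is a contraction of a small ball of $L^rH^1$ with the metric of $L^rL^2$. The conservation laws follow from the identities above. With $\theta=\frac4d(1-\sigma)>0$, interpolation gives
\[
\|\cF(v)\|_{L^{r'}H^s}\lesssim\|v\|^\theta_{L^rL^2}\|v\|_{L^rH^1}^{\frac4d-\theta}\|v\|_{L^rH^s},\qquad s\in\{0,1\}.
\]
If $S(v;I)$ or $S(\ell;I)$ is small in terms of $E$, a continuity argument therefore gives $\|v\|_{L^rH^1}\lesssim E$ and $\|v-\ell\|_{L^rL^2}\leq\frac12\|v\|_{L^rL^2}$. This proves (ii). Claims (i) and (iii) follow by subdividing $I$, using the second bound in \eqref{Fest} for (iii).
\end{proof}

\subsection{Weak limits and a counting lemma}
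The results of this subsection will be applied to both \eqref{res} and \eqref{nls}. We consider functions $v_n\in C(I_n;\cH)$ on intervals $I_n=[a_n,b_n]$ such that
\begin{equation}\label{adm}
\|v_n\|_{L^\infty(I_n;\cH)}\leq E,\qquad\sup_n\|(i\pt_t+\Delta_x)v_n\|_{L^{r'}H^1(I_n)}<\infty.
\end{equation}
We write $\ell_n=e^{i(t-a_n)\Delta_x}v_n(a_n)$.

\begin{lemma}[Limits in a frame]\label{lem limit}
Let $\cO$ be a frame in which $I_n$ tends to an interval with non-empty interior $I$. Along a subsequence, $\cO_nv_n$ converges to some $V\in C(I;\cH)\cap L^rH^1(I)$, weakly in $\cH$ at every time and strongly in $L^2_{\rm loc}(I\times\R^d;H^\sigma(Y))$. The limit of $\ell_n$ in this frame is the incoming wave of $V$.
\end{lemma}

\begin{proof}
The functions $\tilde v_n=\cO_nv_n$ again satisfy \eqref{adm}. Put $f_n(s)=e^{-is\Delta_x}\tilde v_n(s)$, extended by constants to the left and right of $\cO_nI_n$. Then $f_n(-\infty)=(\cO_n\ell_n)(0)$. For $\psi\in\cH$, Duhamel's formula gives
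\[
|(f_n(s_2)-f_n(s_1),\psi)_\cH|\leq C\|e^{is\Delta_x}\psi\|_{L^rH^1([s_1,s_2])}.
\]
So $(f_n)$ is weakly equicontinuous on $[-\infty,\infty]$, and a subsequence converges weakly, uniformly in $s$, to some $f$. Set $V(s)=e^{is\Delta_x}f(s)$. Then $(i\pt_s+\Delta_x)V\in L^{r'}H^1(I)$, so by \eqref{str} the function $f$ is strongly continuous up to the endpoints of $I$. Since $f(\inf I)=f(-\infty)$, the last claim follows.

By \eqref{ls}, the high $x$-frequencies of $\tilde v_n$ are uniformly small in $L^2_{\rm loc}(I\times\R^d;L^2(Y))$. The high $y$-frequencies are uniformly small by the $\cH$-bound, and the remaining part converges pointwise and boundedly. Interpolation with the $\cH$-bound gives the strong convergence.
\end{proof}

\begin{lemma}[Counting lemma]\label{lem count}
Assume \eqref{adm}. Let $J_n^1,\dots,J_n^L\subset I_n$ be intervals with disjoint interiors, and suppose that the incoming waves $\ell_n^l$ of $v_n$ on $J^l_n$ satisfy $S(\ell^l_n;J^l_n)\geq\eta$. Suppose also that the limit of $v_n$ solves \eqref{res} in every frame in which, for some $l$, the limits of $\ell_n^l$ and $J^l_n$ satisfy $S(\ell^l;J^l)>0$. Then in some frame the limit $V$ of $v_n$ is a solution of \eqref{res} on an interval $I$ with
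\[
\|V\|_\cH\leq E,\qquad S(V;I)\geq c(E,\eta)L.
\]
The constant does not depend on $L$ or on the second bound in \eqref{adm}.
\end{lemma}

\begin{proof}
Below, $c$ denotes positive constants depending only on $E$ and $\eta$. For each $l$, Lemma \ref{lem mass bubble} (i) provides a frame $\cO^l$ in which $S(\ell^l;J^l)\geq c$. Let $V^l$ be the limit of $v_n$ in this frame. By Lemma \ref{lem limit} on $J^l_n$, $\ell^l$ is the incoming wave of $V^l$ on $J^l$. Hence $S(V^l;J^l)\geq c$ by Lemma \ref{lem local res} (ii).

By Lemma \ref{lem limit} on $I_n$, the limit of $\ell_n$ in $\cO^l$ is the incoming wave of $V^l$ on its whole interval. By Lemma \ref{lem local res} (ii) again, this limit has $S\geq c$. Lemma \ref{lem mass bubble} (ii) now shows that the frames $\cO^1,\dots,\cO^L$ fall into at most $1/c$ equivalence classes.

One class therefore has at least $cL$ members. The corresponding functions $V^l$ are images of a single solution $V$ under symmetries, and the intervals $J^l$ correspond to intervals with disjoint interiors for $V$. Adding their contributions proves the claim.
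\end{proof}

\subsection{Reduction to a compact solution}
We adapt the reduction of \cite{TVZ08}. Fix $E$, and let $A(\kappa)$ be the supremum of $S(v;I)$ over all solutions with $\|v\|_\cH\leq E$ and $\|v\|^2_2\leq\kappa$. By Lemma \ref{lem local res}, $A(\kappa)$ is finite for small $\kappa$, and Theorem \ref{thm res} amounts to $A(E^2)<\infty$. We assume the contrary and put $\kappa_c=\sup\{\kappa:A(\kappa)<\infty\}\in(0,E^2]$.

Let $\mathbb G$ be the group of unitary maps generated by phase rotations and by the translations, modulations and dilations in $x$. Let $\cC$ be the set of data with $\|\phi\|_\cH\leq E$ and $\|\phi\|_2^2=\kappa_c$ whose solution has infinite $S$ in both time directions.

\begin{lemma}[Compactness]\label{lem ps}
Let $v_n$ be solutions with $\|v_n\|_\cH\leq E$ and $\limsup\|v_n\|_2^2\leq\kappa_c$, whose $S$-norms on $\{t\geq0\}$ and on $\{t\leq0\}$ both tend to infinity. Then, modulo $\mathbb G$, a subsequence of $v_n(0)$ converges in $L^2(X)$ to an element of $\cC$.
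\end{lemma}

\begin{proof}
Let $\ell_n=e^{it\Delta_x}v_n(0)$. Given $L$, choose $I_n=[0,b_n]$ with $S(v_n;I_n)=L\eta_0$, divide it into $L$ intervals with $S=\eta_0$, and apply Lemma \ref{lem count}. Its hypotheses hold by Lemma \ref{lem local res}, by \eqref{Fest} and by the strong convergence in Lemma \ref{lem limit}. Along a diagonal subsequence we obtain frames $\cO^{(L)}$ in which $v_n$ tends to a solution with $S\geq cL$. Its incoming wave $\ell^{(L)}$ is the limit of $\ell_n$ and has the same mass. By the definition of $\kappa_c$, this mass tends to $\kappa_c$ as $L\to\infty$.

Thus for large $L$ the difference $\cO^{(L)}_n\ell_n-\ell^{(L)}$ has asymptotically small mass, and so does the limit of $\ell_n$ in any frame orthogonal to $\cO^{(L)}$. Hence the frames $\cO^{(L)}$ with $L$ large are all equivalent. In any one of them, $\ell_n$ has a limit of mass $\kappa_c$ and therefore converges strongly in $L^2(X)$.

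In this frame the left endpoint of $I_n$ tends to some $s_0\in[-\infty,\infty)$. If $s_0=-\infty$, then $S(\ell_n;(-\infty,0])\to0$. By Lemma \ref{lem local res} (ii), applied backward in time, this contradicts the hypothesis. So $s_0$ is finite and $v_n(0)$ converges modulo $\mathbb G$. The limit lies in $\cC$ by Lemma \ref{lem local res} (iii).
\end{proof}

In particular $\cC$ is non-empty, and it is invariant under $\mathbb G$ and under the flow.

\begin{lemma}[A solution with bounded frequency scale]\label{lem chain}
There are a solution $v$, a number $T>0$, a compact set $\cK'\subset L^2(X)\setminus\{0\}$ which is bounded in $\cH$, and consecutive intervals $J_j=[t_j,t_j+TN_j^{-2}]$, indexed by all $j\geq0$ or by all $j<0$, with the following properties for suitable $x_j,\xi_j\in\R^d$.
\begin{itemize}
\item[(i)] The transform of $v|_{J_j}$ with the parameters $(N_j^{-1},t_j,x_j,\xi_j)$ takes its values in $\cK'$, and $\|v\|_{L^rH^1(J_j)}\lesssim1$.
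\item[(ii)] $N_j\leq1$ and $|\xi_{j+1}-\xi_j|\lesssim N_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $\phi$ normalized if every coordinate hyperplane bisects both $|\phi|_0^2dx$ and $|\hat\phi|_0^2d\xi$, and the unit ball carries half of the latter measure. Every element of $\cC$ can be normalized by an element of $\mathbb G$. Along a convergent sequence in $\cC$ the normalizing parameters stay in a compact set. By Lemma \ref{lem ps}, the set $\cK$ of normalized elements of $\cC$ is therefore compact in $L^2(X)$.

By Lemma \ref{lem local res}, the solutions $v_\phi$ with data $\phi\in\cK$ exist on a common interval $[0,T]$, are bounded in $L^rH^1$ there, and take values in a compact set $\cK'$.

Starting from any $\phi_0\in\cK$, write successively $v_{\phi_j}(T)=g_j\phi_{j+1}$ with $g_j\in\mathbb G$ and $\phi_{j+1}\in\cK$. The $g_j$ stay in a compact set, because a sequence leaving all compact subsets of $\mathbb G$ tends to zero weakly. Gluing the transformed solutions $v_{\phi_j}$ gives all the claims except for $N_j\leq1$.

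If $(N_j)$ is bounded, a rescaling completes the proof. Otherwise choose $j_k\to\infty$ with $N_{j_k}=\max_{j\leq j_k}N_j$. Along a diagonal subsequence, $(\phi_{j_k+j},g_{j_k+j})$ converges for every $j\leq0$, and the limits satisfy the same recursion by Lemma \ref{lem local res} (iii). Gluing them gives a solution with $N_j\leq1$ for all $j<0$.
\end{proof}

\subsection{A long time estimate for finite differences}
For the rest of this section, $v$ is the solution from Lemma \ref{lem chain} and constants may depend on it. For $t\in J_j$ and $h\in\R^d$ define
\[
v^h(t,x)=e^{-ih\cdot\xi_j}v(t,x+h),\qquad\delta_hv=v^h-v.
\]
By the compactness of $\cK'$, there is a bounded non-decreasing function $\varpi$ with $\varpi(0+)=0$ such that $\|\delta_hv(t)\|_2\leq\varpi(N_j|h|)$ on $J_j$. For a union $I$ of consecutive intervals $J_j$ put
\[
K_I=\sum_{J_j\subset I}N_j,\qquad\alpha_I(\tau)=\sup_{|h|\leq\tau}\|\delta_hv\|_{L^\infty_tL^2_{x,y}(I)},\qquad\beta_I(\tau)=\sup_{|h|\leq\tau}\|\delta_hv\|_{L^2_tL^{\bar r}_xL^2_y(I)}.
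\]

\begin{proposition}[Long time estimate]\label{prop lts}
For every finite union $I$ and every $\tau>0$,
\begin{equation}\label{lts}
\alpha_I(\tau)+\beta_I(\tau)\lesssim\min_{J_j\subset I}\varpi(N_j\tau)+K_I\tau+\sum_{M\in2^\Z}\min\{1,M\tau\}\Big(\frac{K_I}M\Big)^{\frac12}\alpha_I(M^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
Let $|h|\leq\tau$. On each $J_j$ the function $v^h$ also solves \eqref{res}. With $W=|v|_\sigma^{4/d}$, \eqref{Fest} gives
\[
|(i\pt_t+\Delta_x)\delta_hv|_0\lesssim\big(W(t,x)+W(t,x+h)\big)|\delta_hv|_0.
\]
By interpolation, $\cK'$ is compact in $L^2(\R^d;H^\sigma(Y))$. Hence for every $\eta>0$ there is $R$ such that on $J_j$
\[
W\leq W'+RN_j^2\mathbf 1_{B_j(t)},\qquad\|W'\|_{L^\infty_tL^{d/2}_x}\leq\eta,\qquad B_j(t)=B\big(x_j+2(t-t_j)\xi_j,R/N_j\big).
\]
At the common endpoint of $J_j$ and $J_{j+1}$, the function $\delta_hv$ jumps by $O(\tau N_j)$ in $L^2(X)$.

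We apply the endpoint case of \eqref{str} on $I$, starting in the interval with the smallest $N_j$. Each jump adds a free wave on a half-line. The contribution of $W'$ is $O(\eta\beta_I(\tau))$. Since $\beta_I(\tau)$ is finite, it is absorbed for a fixed small $\eta$, and this fixes $R$. H\"older's inequality on the balls then gives
\[
\alpha_I(\tau)+\beta_I(\tau)\lesssim\min_{J_j\subset I}\varpi(N_j\tau)+K_I\tau+\sup_{|h|\leq\tau}\Big(\sum_{J_j\subset I}\|\delta_hv\|^2_{X_j}\Big)^{\frac12},
\]
where $\|g\|^2_{X_j}=N_j^2\sup_{x_0}\int_{J_j}\int_{x_0+B_j(t)}|g|_0^2\,dxdt$. It remains to show that
\begin{equation}\label{core}
\|\delta_hv\|_{X_j}\lesssim\sum_{M\in2^\Z}\min\{1,M\tau\}(N_j/M)^{\frac12}\alpha_I(M^{-1}).
\end{equation}

After a Galilean transformation we may assume $\xi_j=0$. Let $\dot P_M$ be the homogeneous Littlewood--Paley projections in $x$. Their kernels have mean zero, so $\dot P_Mg=\int M^dk(Mh')\delta_{h'}g\,dh'$ with a Schwartz function $k$. By \eqref{Fest}, Lemma \ref{lem local res} (iii) and the triangle inequality,
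\[
\|\delta_{h'}\cF(v)\|_{L^{r'}L^2(J_j)}\lesssim\|\delta_{h'}v\|_{L^rL^2(J_j)}\lesssim\|\delta_{h'}v(t_j)\|_2\leq(1+M|h'|)\alpha_I(M^{-1}).
\]
Hence \eqref{ls} gives $\|\dot P_Mv\|_{X_j}\lesssim(N_j/M)^{1/2}\alpha_I(M^{-1})$. On the range of $\dot P_M$, the operator $\delta_h$ is a convolution with a kernel of $L^1$-norm $O(\min\{1,M\tau\})$. The norm of $X_j$ is translation invariant, so \eqref{core} follows by summing in $M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm res}}
\begin{proof}[Proof of Theorem \ref{thm res}]
We show that the solution of Lemma \ref{lem chain} cannot exist.

\subsubsection*{Step 1: The case $\sum_jN_j<\infty$}
Let $I$ be the union of the $J_j$ with $|j|\geq n$, and let $K=K_I$. We apply \eqref{lts} to finite unions exhausting $I$. Since $N_j\to0$, we obtain, uniformly in $n$,
\[
\alpha_I(\tau)\lesssim K\tau+\sum_{M\in2^\Z}\min\{1,M\tau\}(K/M)^{\frac12}\alpha_I(M^{-1}).
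\]
The terms with $M\leq K$ add up to $O(K\tau)$. Consequently, a bound $\alpha_I(\tau)\lesssim\min\{1,K\tau\}^s$ with $s\neq\frac12$ implies the same bound with $s$ replaced by $\min\{s+\frac12,1\}$. The bound holds for $s=0$. It thus holds for $s=\frac12$, a fortiori for $s=\frac14$, then for $s=\frac34$, and finally for $s=1$. Letting $\tau\to0$ yields
\begin{equation}\label{small}
\|\nabla^{\xi_j}v(t)\|_2\lesssim\sum_{|i|\geq|j|}N_i\qquad\text{for }t\in J_j.
\end{equation}

By Lemma \ref{lem local res} (iii) and \eqref{Fest}, on each $J_j$ we have $\nabla_xv\in L^rL^2$ and $\nabla_x\cF(v)\in L^{r'}L^2$. It follows that $v\in L^{\frac{2(d+2)}{d-2}}L^2$ and $\cF(v)\in L^2L^2$ there. These bounds justify, by regularization as in \cite{Ozawa}, the conservation of the momentum and of the energy $\frac12\|\nabla_xv\|_2^2+\int\cG(v)\,dx$. Hence
\[
\mathcal E=\frac12\min_\xi\|\nabla^\xi v(t)\|_2^2+\int\cG(v(t))\,dx
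\]
is constant in time. By \eqref{Fest} and the H\"older and Sobolev inequalities,
\[
\int\cG(v)\,dx\lesssim E^{\frac4d}\|v\|^2_{L^{\bar r}_xL^2_y}\lesssim\|\nabla^{\xi_j}v\|_2^2.
\]
Letting $|j|\to\infty$ in \eqref{small} gives $\mathcal E=0$. Then $\nabla^\xi v(t)=0$ for some $\xi$, so $v=0$, a contradiction.

\subsubsection*{Step 2: The case $\sum_jN_j=\infty$}
Let $I$ be the union of the $J_j$ with $|j|\leq n$, so that $K=K_I\to\infty$. Fix $\ve\in(0,1)$ and put $\tau=\ve/K$. Below, $o(1)$ refers to $n\to\infty$ with $\ve$ fixed, and the implicit constants do not depend on $\ve$. Since $N_j\leq1$, we have $\alpha_I\leq\varpi$. By \eqref{lts} and dominated convergence,
\begin{equation}\label{beta}
\alpha:=\alpha_I(\tau)=o(1),\qquad\beta:=\beta_I(\tau)\lesssim\ve+o(1).
\end{equation}

Let $\varphi=\tau^{-d}\varphi_0(\cdot/\tau)$, where $0\leq\varphi_0\in C_c^\infty(B(0,1))$ has integral one, and put $w=\int\varphi(h)v^h\,dh$. On each $J_j$ we have $(i\pt_t+\Delta_x)w=\cF(w)+e$, where
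\[
e=\int\varphi(h)\big(\cF(v^h)-\cF(w)\big)dh,\qquad\text{and}\qquad\nabla^{\xi_j}w=-\int\nabla\varphi(h)\,\delta_hv\,dh.
\]
The functions $|v^h|_\sigma^{4/d}$ and $|w|_\sigma^{4/d}$ are bounded in $L^\infty_tL^{d/2}_x$. Writing $\xi=\xi_j$ on $J_j$, we therefore have on $I$
\[
\|w-v\|_{L^\infty_tL^2_{x,y}}\leq\alpha,\quad\|\nabla^\xi w\|_{L^\infty_tL^2_{x,y}}\lesssim\frac\alpha\tau,\quad\|\nabla^\xi w\|_{L^2_tL^{\bar r}_xL^2_y}\lesssim\frac\beta\tau,\quad\|e\|_{L^2_tL^{\bar r'}_xL^2_y}\lesssim\beta.
\]
Since $\varphi$ and $\la\cF(g),g\ra$ are real, symmetrization gives the pointwise identity
\[
\ima\la e,w\ra=-\frac12\iint\varphi(h)\varphi(h')\ima\big\la\cF(v^h)-\cF(v^{h'}),v^h-v^{h'}\big\ra\,dhdh'.
\]
Hence $\|\ima\la e,w\ra\|_{L^1(I\times\R^d)}\lesssim\beta^2$. We apply Lemma \ref{lem mor} on each $J_j$ and add the inequalities. The error integrals contribute $O(\beta^2/\tau)$, and the values of $\cI(w)$ at the two endpoints of $I$ contribute $O(\alpha/\tau)$.

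We still have to estimate the jumps of $\cI(w)$. At the common endpoint of $J_j$ and $J_{j+1}$, the jump of $w$ is
\[
[w]=\int\tilde\varphi(h)v^h\,dh,\qquad\tilde\varphi(h)=\varphi(h)\big(e^{-ih\cdot(\xi_{j+1}-\xi_j)}-1\big),
\]
where $v^h$ is defined with $\xi_j$. We have $\|\tilde\varphi\|_{L^1}\lesssim\tau N_j$ and $\|\nabla\tilde\varphi\|_{L^1}\lesssim N_j$. Thus $\|[w]\|_2\lesssim\tau N_j$ and $\|\nabla^{\xi_j}[w]\|_2\lesssim\alpha N_j$. As $\cI$ is a quartic form with a single derivative $\nabla^{\xi_j}$, it jumps by $O(\alpha N_j)$. Altogether, \eqref{beta} gives
\[
\int_I\cQ(w)\,dt\lesssim\frac{\beta^2}\tau+\frac\alpha\tau+\alpha K\lesssim(\ve+o(1))K.
\]

On the other hand, by the compactness of $\cK'$ and $\alpha=o(1)$, for $t\in J_j$ a fixed amount of the mass of $w(t)$ lies in a ball of radius $O(1/N_j)$. So $\cQ(w)\gtrsim N_j^3$ on $J_j$, and $\int_I\cQ(w)\,dt\gtrsim K$. For small $\ve$ and large $n$ this is a contradiction.
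\end{proof}

\section{Large data scattering: Proof of Theorem \ref{thm main}}\label{sec main}
From now on $\mu_0\geq0$ and $\mu_1\geq0$ denote the total coefficients of $|u|^{\frac4d}u$ and of $|u|^{\frac4{D-2}}u$ in $F(u)$.

\subsection{Local theory and a priori bounds}\label{sub local}
A solution of \eqref{nls} is a function $u\in C(I;H^1(X))$ which satisfies Duhamel's formula and has $\omega(u;J)<\infty$ for every compact $J\subset I$. By \eqref{str}, Proposition \ref{prop Z} (i) and the Christ--Kiselev lemma,
\begin{equation}\label{strX}
\|u\|_{L^\infty_tH^1_{x,y}\cap Z\cap L^b}+\|\cD u\|_{L^rL^2}\lesssim\|u(t_0)\|_{H^1}+\|\cD(i\pt_t+\Delta)u\|_{L^{r'}L^2}.
\end{equation}
By \eqref{range}, $|F'(u)|\lesssim|u|^{\frac4d}+|u|^{\frac4{D-2}}$. Hence
\begin{equation}\label{nonlin}
\begin{aligned}
\|\cD F(u)\|_{L^{r'}L^2(I)}&\lesssim\omega(u;I)^{\frac2{d+2}}\|\cD u\|_{L^rL^2(I)},\\
\|F(u)-F(\tilde u)\|_{L^{r'}L^2(I)}&\lesssim\big(\omega(u;I)+\omega(\tilde u;I)\big)^{\frac2{d+2}}\|u-\tilde u\|_{L^rL^2(I)}.
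\end{aligned}
\end{equation}
On a short interval the Duhamel map is thus a contraction of $\{\|u\|_Z+\|\cD u\|_{L^rL^2}\leq\eta\}$, with $\eta$ small, in the metric of $L^rL^2$. This gives local existence, and the second line of \eqref{nonlin} gives uniqueness. By subdivision, both sides of \eqref{strX} are bounded by $C(\omega(u;I))\|u(t_0)\|_{H^1}$. Consequently, if $\omega$ is finite up to an endpoint of $I$, then $e^{-it\Delta}u(t)$ converges in $H^1$ there, and $u$ extends or scatters.

Since $u\in L^r\cap L^b$, we have $F(u)\in L^2_{t,x,y}$ locally in time. Mass and energy are therefore conserved, by the argument of \cite{Ozawa}, and
\begin{equation}\label{H1}
\|u\|_{L^\infty_tH^1_{x,y}}\leq E
\end{equation}
with $E$ depending only on $\|u_0\|_{H^1}$.

Lemma \ref{lem mor} applies to $w=e^{-it\Delta_y}u$ with $e=0$ and $\cP=\int_Y(\frac{\mu p}{p+2}|u|^{p+2}+\frac q{q+2}|u|^{q+2})$. It gives $\int_I\cQ(u)\,dt\lesssim E^4$. For $g=|u(t)|_0$, the Gagliardo--Nirenberg inequality on unit cubes $B$ gives
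\[
\|g\|_{L^r}^r\lesssim\sup_B\|g\|_{L^2(B)}^{\frac4d}\|g\|_{H^1}^2\lesssim E^2\cQ(u(t))^{\frac1d}.
\]
We conclude that
\begin{equation}\label{mor}
\mathfrak M(u;I):=\int_I\|u(t)\|^{rd}_{L^r_xL^2_y}\,dt\leq C(E).
\end{equation}

\subsection{Solutions with small Morawetz norm}

\begin{proposition}\label{prop key}
For every $E$ there are $L$ and $\vartheta>0$ such that every solution on a compact interval $I$ with \eqref{H1} and $\mathfrak M(u;I)\leq\vartheta$ satisfies $\omega(u;I)\leq L$.
\end{proposition}

\begin{proof}
Let $L$ be an integer for which no $\vartheta$ works. Then there are solutions $u_n$ on $I_n=[a_n,b_n]$ which satisfy \eqref{H1} and
\[
\omega(u_n;I_n)=L,\qquad\mathfrak M(u_n;I_n)\to0.
\]
We show that $L\leq C(E)$. Throughout the proof, $c$ denotes positive constants depending on $E$ but not on $L$. By Subsection \ref{sub local},
\begin{equation}\label{CL}
\|u_n\|_{L^b(I_n\times X)}+\|\cD F(u_n)\|_{L^{r'}L^2(I_n)}\leq C_L.
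\end{equation}

\subsubsection*{Step 1: Extraction of $L$ concentrating free waves}
Divide $I_n$ into $L$ intervals $J$ with $\omega(u_n;J)=1$, and each $J$ into $k$ intervals $J_i$ with $\omega(u_n;J_i)=1/k$. Let $\ell_i$ be the incoming wave of $u_n$ on $J_i$, and let $g_i=\|\cD u_n\|_{L^rL^2(J_i)}$. Then $\sum_ig_i^r\lesssim E^r$. By \eqref{strX} and \eqref{nonlin}, $\|u_n-\ell_i\|_{Z(J_i)}\lesssim k^{-\frac2{d+2}}g_i$. Since $r_*\geq r$, we obtain for large $k$
\[
1=\sum_i\omega(u_n;J_i)\lesssim\sum_i\omega(\ell_i;J_i)+E^rk^{-\frac{2r}{d+2}}.
\]
For a suitable $k=k(E)$ it follows that $\omega(\ell_i;J_i)\geq c$ for some $i$.

By Proposition \ref{prop Z} (ii), we have found intervals $J^1_n,\dots,J^L_n\subset I_n$ with disjoint interiors such that the incoming waves $\ell^l_n$ of $u_n$ on $J_n^l$ satisfy
\[
\text{(a)}\quad S(\ell^l_n;J^l_n)\geq c\qquad\text{or}\qquad\text{(b)}\quad\|\ell^l_n\|_{L^b(J^l_n\times X)}\geq c.
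\]
Along a subsequence, the alternative depends only on $l$.

\subsubsection*{Step 2: No concentration of mass on intervals of bounded length}
We claim that for every $l$
\begin{equation}\label{van}
\sup\big\{S(\ell^l_n;J'):J'\subset J^l_n,\ |J'|\leq1\big\}\to0.
\end{equation}
Let $t'=\inf J'$ and $R>1$. In the Duhamel integral for $u_n-\ell^l_n$, the times before $t'-R$ contribute $O(C_LR^{-1/r})$ in $L^\infty_t(J';L^r_xL^2_y)$, by \eqref{disp}, H\"older's inequality and \eqref{CL}. By \eqref{str} and \eqref{nonlin}, both the contribution of the remaining times and $u_n$ itself are bounded in $L^rL^2(J')$ by
\[
C_L\|u_n\|_{L^rL^2([t'-R,t'+1]\cap I_n)}\leq C_{L,R}\,\mathfrak M(u_n;I_n)^{\frac1{rd}}.
\]
Letting first $n\to\infty$ and then $R\to\infty$ proves \eqref{van}.

\subsubsection*{Step 3: The number of indices of type (a)}
The functions $v_n=e^{-it\Delta_y}u_n$ satisfy \eqref{adm}, and their incoming waves on $J^l_n$ are $e^{-it\Delta_y}\ell^l_n$. We verify the remaining hypothesis of Lemma \ref{lem count}. Consider a frame in which one of these waves has a limit with $S>0$ on the limit of $J_n^l$. By \eqref{van} and weak lower semicontinuity, $\ld_n\to\infty$.

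The function $\tilde v_n=\cO_nv_n$ solves
\[
(i\pt_s+\Delta_x)\tilde v_n=\gamma_n^{-1}F_n(\gamma_n\tilde v_n),\qquad\gamma_n(s)=e^{i(t_n+\ld_n^2s)\Delta_y},\qquad F_n(\zeta)=\ld_n^{2+\frac d2}F(\ld_n^{-\frac d2}\zeta).
\]
In $F_n$ the term $F_\infty(\zeta)=\mu_0|\zeta|^{4/d}\zeta$ is unchanged, and the coefficients of the higher powers tend to zero. Let $V$ be the limit from Lemma \ref{lem limit}. We may assume that $\tilde v_n\to V$ in $H^\sigma(Y)$ for almost every $(s,x)$. Since $H^\sigma(Y)\subset L^{2(q+1)}(Y)$,
\[
\gamma_n^{-1}F_n(\gamma_n\tilde v_n)-\gamma_n^{-1}F_\infty(\gamma_nV)\to0\quad\text{in }L^2(Y)
\]
for almost every $(s,x)$. Both terms are bounded in $L^{r'}L^2$, so their difference also tends to zero weakly in that space.

It remains to see that $\gamma_n^{-1}F_\infty(\gamma_nV)\rightharpoonup\cF(V)$. If $V$ is an $H^1(Y)$-valued step function of $(s,x)$, this is the convergence of long time means to the Haar integral. The general case follows by approximating $V$ in $L^rH^1$. Thus $V$ solves \eqref{res}.

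By Lemma \ref{lem count} and Theorem \ref{thm res}, there are at most $C(E)$ indices of type (a).

\subsubsection*{Step 4: Euclidean limits}
Let $l$ be of type (b). Lemma \ref{lem energy bubble}, applied to $\ell^l_n$ on $J_n^l$, provides parameters $(\ld_n,t_n,z_n)$, and \eqref{van} forces $\ld_n\to0$. Identify $T_{z_n}X$ with $\R^d\times\R^m$ isometrically, and rescale functions by
\[
\tilde u(s,z)=\ld_n^{\frac{D-2}2}u\big(t_n+\ld_n^2s,\exp_{z_n}(\ld_nz)\big).
\]
The rescaled metrics converge to the Euclidean metric in $C^\infty_{\rm loc}(\R^D)$. By \eqref{H1} and the equation, $\tilde u_n$, $\nabla\tilde u_n$ and $\pt_s\tilde u_n$ are bounded, uniformly in time, in $L^{\frac{2D}{D-2}}$, $L^2$ and $H^{-1}_{\rm loc}$ respectively. Hence $\tilde u_n\to V^l$ in $L^2_{\rm loc}$, locally uniformly in time, where
\[
(i\pt_s+\Delta)V^l=\mu_1|V^l|^{\frac4{D-2}}V^l,\qquad\|V^l\|_{L^\infty\dot H^1}\leq E.
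\]
The $L^b$-norm of $u_n$ and the $L^{r'}L^2$-norm of $\nabla F(u_n)$ are invariant under this scaling. So \eqref{CL} shows that $V^l\in L^b$ and that the gradient of the right-hand side lies in $L^{r'}_{s,x}L^2_y$. By \eqref{str} with values in $L^2(\R^m)$, $V^l$ is continuous in $\dot H^1$ and has an incoming wave. Thus Theorem \ref{thm euc} applies to $V^l$. In the same way, $H^1$-bounded sequences of free waves on $X$ converge to free waves on $\R^D$.

Let $J_n$ be either $J^l_n$ or $I_n$, let $J$ be its rescaled limit, and let $\ell$ be the limit of the incoming waves of $u_n$ on $J_n$. We claim that $\ell$ is the incoming wave of $V^l$ on $J$. If $\inf J$ is finite, this follows from the equicontinuity in time. Suppose that $\inf J=-\infty$, and let $R>0$. The free waves which agree with $u_n$ at time $t_n-R\ld_n^2$ converge to $e^{i(s+R)\Delta}V^l(-R)$. They differ from the incoming waves by the Duhamel integral over the earlier times. On the rescaled manifold, \eqref{disp}, H\"older's inequality and \eqref{CL} bound this integral at time $s=0$, and in the limit we obtain
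\[
\big\|\nabla\big(e^{iR\Delta}V^l(-R)-\ell(0)\big)\big\|_{L^r_xL^2_y}\lesssim C_LR^{-\frac1r}.
\]
Letting $R\to\infty$ proves the claim.

\subsubsection*{Step 5: The number of indices of type (b)}
Let $J^l$ be the rescaled limit of $J_n^l$. The lower bound of Lemma \ref{lem energy bubble} passes to the limit, so the limit of $\ell^l_n$ has norm at least $c$ in $L^b(J^l\times\R^D)$. By Step 4 for $J^l_n$ and Theorem \ref{thm euc},
\begin{equation}\label{lowb}
\|V^l\|_{L^b(J^l\times\R^D)}\geq c.
\end{equation}
By Step 4 for $I_n$ and Theorem \ref{thm euc}, the limit of the single sequence $\ell_n=e^{i(t-a_n)\Delta}u_n(a_n)$ also has $L^b$-norm at least $c$ in each of these rescalings.

Call two indices equivalent if their parameters satisfy
\[
\sup_n\Big(\Big|\log\frac{\ld_n}{\ld_n'}\Big|+\frac{|t_n-t_n'|}{\ld_n^2}+\frac{\operatorname{dist}(z_n,z_n')}{\ld_n}\Big)<\infty.
\]
Along a subsequence, this expression tends to infinity for all other pairs. For such a pair and fixed $R$, the two regions $\{|t-t_n|\leq R\ld_n^2\}\times B(z_n,R\ld_n)$ meet in a set of vanishing relative measure in the larger one. Since $\|\ell_n\|_{L^b(\R\times X)}\lesssim E$, the proof of Lemma \ref{lem mass bubble} (ii) shows that there are at most $C(E)$ equivalence classes.

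Within one class, the changes of coordinates converge to compositions of translations, orthogonal maps and dilations. The functions $V^l$ of the class are therefore images of one solution under symmetries, and the $J^l$ correspond to intervals with disjoint interiors. By \eqref{lowb} and the global bound in Theorem \ref{thm euc}, the class has at most $C(E)$ members.

Hence there are at most $C(E)$ indices of type (b). Together with Step 3 this gives $L\leq C(E)$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm main}]
Let $u$ be the maximal solution with datum $u_0$, let $E$ be as in \eqref{H1}, and let $L$ and $\vartheta$ be given by Proposition \ref{prop key}. By \eqref{mor}, every compact subinterval $I$ of the lifespan splits into at most $1+C(E)/\vartheta$ intervals on which $\mathfrak M\leq\vartheta$. Therefore
\[
\omega(u;I)\leq L\big(1+C(E)/\vartheta\big),
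\]
uniformly in $I$. By Subsection \ref{sub local}, $u$ is global, obeys the stated space-time bounds, and scatters in $H^1(X)$ in both time directions.
\end{proof}

\end{document}
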